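\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\cx{{\mathbb C}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\X{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\cN{{\mathcal N}}
\def\F{{\mathcal F}}
\def\CM{\overline{{\mathcal M}}}
\def\bb{{\boldsymbol\beta}}
\def\mm{{\mathbf m}}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\vir{{vir}}

\begin{document}

\title{\bf A Universal Formula for the GW Invariants\\ of Projective Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We express all descendant Gromov-Witten invariants of a smooth projective surface, in every genus and every nonzero class, in terms of its Seiberg-Witten invariants and one universal power series. In particular, this determines the GW theory of all projective surfaces with $p_g=0$, including those of general type.
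\end{abstract}

\vspace{.5cm}

Let $X$ be a smooth complex projective surface with canonical class $K$. If $p_g>0$, a holomorphic 2-form confines the Gromov-Witten (GW) theory of $X$ to a canonical divisor (cf. \cite{LP}, \cite{KL}). In this way Lee \cite{L} finished the calculation of the dimension zero invariants of elliptic surfaces with $p_g>0$. They repackage the Seiberg-Witten (SW) invariants, in accordance with the theorems of Taubes \cite{T} and Ionel-Parker \cite{IP}. Those theorems concern embedded curves and covers of tori. They do not reach curves of lower genus or descendant invariants, and when $p_g=0$ there is no 2-form to use. We show that the SW invariants nevertheless determine the whole descendant theory of every projective surface.

For formal classes $\gamma_0,\gamma_1,\ldots\in H^*(X)$, collect the connected invariants in the series
$$
GW_X\,=\,\exp\Big(\sum_{\beta\ne0}\,\sum_{g,n}\,\frac{t^\beta}{n!}\,
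\Big\la\Big(\sum_k\tau_k(\gamma_k)\Big)^n\Big\ra_{g,\beta}\Big),
\qquad \beta\in H^2(X;\Z).
$$
No genus variable is needed, because the dimension constraint recovers $g$ from $\beta$ and the insertions.

The Hilbert scheme $H_\beta$ of effective divisors of class $\beta$ has a virtual class of dimension $d(\beta)=\frac12(\beta^2-K\beta)$. The integrals over $[H_\beta]^\vir$ of products of K\"unneth components of the universal divisor are the SW invariants of $\beta$, taken in the K\"ahler chamber if $p_g=0$ (\cite{DKO}, \cite{CK}). A {\em sequence} will mean a sequence $\bb=(\beta_1,\beta_2,\ldots)$ of classes, almost all zero. Let $D_j$ be the universal divisor over $H_{\beta_j}$, and set $|\bb|=\sum j\beta_j$ and
\begin{equation}\label{weight}
w(\bb)\,=\,\prod_{i<j}\Big(\frac{j+i}{j-i}\Big)^{2\beta_i\beta_j}\;
\prod_j\, j^{\,2\beta_j^2-d(\beta_j)}\Big(\frac{(j-1)!^{\,2}}{2^{j-1}}\Big)^{K\beta_j}.
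\end{equation}

\begin{mthm}
There is a power series $\Phi(a_1,a_2,\ldots;K,c\,;x_0,x_1,\ldots)$ with rational coefficients such that, for every smooth projective surface $X$,
$$
GW_X\,=\,\sum_{\bb}\,w(\bb)\,t^{|\bb|}\int_{\prod_j[H_{\beta_j}]^\vir}
\exp\int_X\Phi\big(D_1,D_2,\ldots;K,c_2(X);\gamma_0,\gamma_1,\ldots\big).
$$
Each coefficient of $\Phi$ can be computed from finitely many equivariant GW invariants of toric surfaces.
\end{mthm}

The same formula holds for families of surfaces (Theorem~\ref{family}). We do not find $\Phi$ in closed form. But toric invariants are computable by localization \cite{GP}, so the theorem is an algorithm for all GW invariants of $X$.

\begin{cor}\label{smooth}
The descendant GW invariants of a compact K\"ahler surface are determined by its cohomology ring, its canonical class and its SW invariants. They are preserved by every orientation preserving diffeomorphism that matches the canonical classes and, if $p_g=0$, the components of the positive cones containing the K\"ahler classes.
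\end{cor}

\begin{cor}\label{pgzero}
Suppose $p_g=b_1=0$. Let $\Sigma$ be the set of classes $\beta$ with $d(\beta)\geq0$ that are zero or effective. Then
$$
GW_X=\sum_{\beta_j\in\Sigma}w(\bb)\,t^{|\bb|}\,\Big[\prod_j h_j^{d(\beta_j)}\Big]
\exp\int_X\Phi\big(\beta_1+h_1,\beta_2+h_2,\ldots;K,c_2(X);\gamma\big),
$$
where the square brackets extract a coefficient.
\begin{enumerate}
\item[(a)] If $X$ is minimal of general type, then $\Sigma=\{0\}\cup\{\beta\neq K:\beta^2\geq K\beta>0\}$. So the GW theory of $X$ depends only on $H^2(X;\Z)$, the intersection form and $K$.
\item[(b)] If $X$ is relatively minimal elliptic, with fiber $F$ and multiple fibers $F_{m_k}$, then $\Sigma$ consists of the classes with $d(\beta)\geq 0$ and $\beta F>0$, together with the nonnegative integer combinations of $F$ and the $F_{m_k}$.
\end{enumerate}
\end{cor}

Part (b) covers the Enriques and Dolgachev surfaces. Part (a) covers, for example, the fake projective planes, which are rigid and have neither a 2-form nor a torus action.

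Some pieces of this picture are known. Rational and ruled surfaces can be computed by localization and degeneration (\cite{GP}, \cite{MP1}), and Enriques surfaces were studied by degeneration in \cite{MP2}. The stationary theory of an exceptional curve was found in \cite{GKLS}; we use it only to identify some constants at the end. For point insertions and a sufficiently ample class, the curve counts are given by the universal polynomials conjectured by G\"ottsche \cite{G} and proved in \cite{Tz} and \cite{KST}. For $p_g=b_1=0$ these polynomials are the term $\bb=(\beta,0,0,\ldots)$ of our formula. Kool \cite{K} related the corresponding stable pair invariants to SW invariants.

In Section 2 we pass from invariants without insertions to stable pairs on the canonical bundle, using Pardon's theorem \cite{P}. Oberdieck and Pandharipande \cite{OP} used that theorem in a similar way for Hodge integrals on $K3$ and Abelian surfaces. Stable pairs give a sum over sequences, by the method of Gholampour and Thomas \cite{GT}. The GW invariant is a limit of this sum, and the first main point is that the limit can be taken term by term. We prove this in Section 3 with model surfaces on which a single sequence dominates. The second main point, proved in Section 4, is that every descendant can be traded for the blow-up of a moving point. Families of blow-ups go back to the work of Vainsencher \cite{V} and Liu \cite{Liu} on nodal curves, and McDuff and Siegel \cite{MS} traded tangency conditions for blow-ups in genus zero. Section 5 combines these steps.

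\section{Family GW Invariants}

A {\em family} is a morphism $\pi:\X\to B$ to a smooth connected projective variety, where $\X$ is a finite disjoint union of smooth projective $B$-schemes whose fibers are connected surfaces, and $R^2\pi_*\Z$ is constant. Classes $\beta$ lie in the stalk of this sheaf. Put $K=c_1(\omega_\pi)$ and $c=c_2(T_\pi)$. We write $\pi$ also for its base changes, and $p$ for the map from any moduli space to $B$. Cohomology is rational and degrees are complex degrees. Odd classes are multiplied by anticommuting parameters, so that all insertions are even.

Let $\CM'_{g,n}(\X/B,\beta)$ be the space of stable maps to the fibers whose domain may be disconnected but has no contracted connected component. For $\gamma_1,\ldots,\gamma_n\in H^*(\X)$ and $\tau=\prod\tau_{k_i}(\gamma_i)$, set
$$
Z_\beta(\tau)\,=\,\sum_g\,p_*\Big(\prod_i\psi_i^{k_i}\,ev_i^*\gamma_i\cap[\CM'_{g,n}(\X/B,\beta)]^\vir\Big)\ \in H^*(B).
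$$
The virtual dimension relative to $B$ is $g-1-K\beta+n$. We write $Z_\beta$ when $n=0$. For $I\subset\{1,\ldots,n\}$, let $\tau_I$ and $\gamma_I$ be the products over $I$, and let $k_I=(k_i)_{i\in I}$.

The relative Hilbert scheme $H_\beta$ has a relative perfect obstruction theory with virtual tangent bundle $R\pi_*(\O(D)-\O)$ \cite{DKO}. The fiber product $H_\bb$ of the $H_{\beta_j}$ thus has a virtual class of relative dimension $d(\bb)=\sum d(\beta_j)$. Let
$$
R\,=\,\varprojlim_r\ \Q[[a_1,\ldots,a_r,K,c]],\qquad \deg a_j=\deg K=1,\quad \deg c=2,
$$
where the transition maps set the last variable $a_r$ to zero. Substituting $a_j=D_j$ turns an element of $R$ into a class on $\X\times_BH_\bb$. Given $\Phi_\emptyset\in R$ of order at least 3, and a rule $U$ that assigns a cohomology class to each $H_\bb$, put
\begin{equation}\label{bracket}
\la U\ra_\beta\,=\,\sum_{|\bb|=\beta}w(\bb)\,p_*\big(e^{\pi_*\Phi_\emptyset}\,U\cap[H_\bb]^\vir\big).
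\end{equation}
Only finitely many $H_\bb$ in this sum are nonempty.

\begin{theorem}\label{family}
There are unique series $\Phi_{k_1\cdots k_n}\in R$, $n\geq 0$, which vanish at $a=0$ and are symmetric in the $k_i$, with $\Phi_\emptyset$ of order at least 3, such that for every family
\begin{equation}\label{main}
Z_\beta(\tau)\,=\,\Big\la\,\sum_P\,\prod_{I\in P}\pi_*\big(\gamma_I\,\Phi_{k_I}\big)\Big\ra_\beta .
\end{equation}
Here $P$ runs over the set partitions of $\{1,\ldots,n\}$.
\end{theorem}

We will compare virtual classes by the following lemma. Recall that every quasi-projective scheme carries an affine bundle whose total space is affine (Jouanolou's trick).

\begin{lemma}\label{zero}
Let $\iota:Y'\to Y$ be a closed embedding of quasi-projective schemes with perfect obstruction theories. Suppose $T^\vir_{Y'}=\iota^*(T^\vir_Y-G)$ for a class $G\in K^0(Y)$. Suppose also that, on an affine bundle over $Y$ with affine total space, $G$ is represented by a vector bundle with a section whose zero scheme is the preimage of $Y'$. Then $\iota_*[Y']^\vir=c_{{\rm rk}\,G}(G)\cap[Y]^\vir$.
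\end{lemma}

\begin{proof}
Pull-back to an affine bundle is injective on Chow groups, so we may assume that $Y$ is affine and $G$ is a vector bundle. Let $E_Y\to L_Y$ be the obstruction theory. Its cone lies in degrees $\leq-2$ and $Y'$ is affine, so the differential $\iota^*G^\vee\to\iota^*L_Y$ of the section lifts to $\iota^*E_Y$. The cone of the lift is a second perfect obstruction theory on $Y'$, compatible with $E_Y$. By functoriality \cite{Ma}, its virtual class is the localized Euler class of $G$ applied to $[Y]^\vir$. By Siebert's formula \cite{S}, a virtual class depends only on the scheme and the $K$-theory class of $T^\vir$. So this class is $[Y']^\vir$.
\end{proof}

\section{Stable Pairs}

Let $Y\to B$ be the total space of $\omega_\pi$. It is a family of Calabi-Yau threefolds, and $T=\cx^*$ scales the fibers of $\omega_\pi$ by a character $\mathfrak t$ with first Chern class $t$. Let $P_\chi$ be the space of stable pairs of class $\beta$ and Euler characteristic $\chi$ on the fibers of $Y$. Its fixed locus is projective. Define
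$$
PT_\beta\,=\,\sum_\chi q^\chi\,p_*\Big(\frac{[P_\chi^T]^\vir}{e(N^\vir)}\Big)\Big|_{t=1}\ \in H^*(B)((q)).
$$
Let $\Lambda\subset\Q((q))$ be the ring of rational functions that are regular at $q=-1$, and put $\hbar=(1+q)^2/q$. Let $\widetilde{PT}_\beta$ be obtained by multiplying the degree $e$ part of $PT_\beta$ by $\hbar^{e-K\beta}$.

\begin{lemma}\label{pardon}
$\widetilde{PT}_\beta$ lies in $H^*(B)\otimes\Lambda$, and its value at $q=-1$ is $Z_\beta$.
\end{lemma}

\begin{proof}
We use the following case of Theorem 1.7 of \cite{P}. Take a smooth family of Calabi-Yau threefolds, not necessarily proper, over a smooth variety. Let $\eta$ be a compactly supported cohomology class on the space of compact 1-cycles in the fibers. Then the series $\sum q^\chi\int_{[P_\chi]^\vir}\eta$ is a rational function, and it equals $\sum u^{2g-2}\int_{[\CM'_g]^\vir}\eta$ when $-q=e^{iu}$.

Let $\cZ$ be the space of cycles of class $\beta$ in the fibers of $Y$. The fixed cycles are those in the zero section, so $\cZ^T$ is compact. The circle acts with finite stabilizers on the finite dimensional space $\cZ\setminus\cZ^T$. Hence, for large $N$, the class $t^N$ lifts to some $\eta\in H^*_T(\cZ,\cZ\setminus\cZ^T)$. Given $\alpha\in H^{2k}(B)$, put $n=N+k-\dim B$. Apply Pardon's theorem to $\alpha\eta$ and the family over $B\times\P^n$ obtained from $Y$ by the Borel construction. The two integrals are the coefficients of $t^n$ in the equivariant integrals of $\alpha\eta$, which we evaluate by virtual localization \cite{GP}. Since $\eta$ restricts to $t^N$ on the fixed loci and $\alpha$ is arbitrary, $PT_\beta$ is rational and
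$$
PT_\beta\,=\,\sum_{g}\sum_{j\geq0}u^{2g-2}\,p_*\big(c_j(-R\Gamma f^*\omega_\pi)\cap[\CM'_{g}(\X/B,\beta)]^\vir\big),
$$
where $f$ is the universal map. A term of degree $e$ has $g-1=K\beta-e+j$. The lemma follows because $\hbar=u^2+O(u^4)$.
\end{proof}

Choose $r$ so that $\beta_j=0$ for $j>r$ whenever $|\bb|=\beta$ and $H_\bb\neq\emptyset$. For $n_1,\ldots,n_r\geq 0$, consider the fiber product with relative Hilbert schemes of points
$$
\varpi:\ H_\bb\times_B\X^{[n_1]}\times_B\cdots\times_B\X^{[n_r]}\,\to\,H_\bb .
$$
Let $\cZ_j$ be the universal subschemes and $I_j$ their ideals, with $n_{r+1}=0$ and $I_{r+1}=\O$. Put $L_j=\O(D_j)$ and $J_j=I_j\otimes L_j\otimes\cdots\otimes L_r$. In $K$-theory, with $y=(\omega_\pi\otimes\mathfrak t)^{-1}$, define
$$
F=\sum_{j=1}^r\,(1-J_j^\vee)\,y^{j-1},\qquad G_j=R\pi_*\big(L_j-I_{j+1}^\vee I_j L_j\big),
$$
\begin{equation}\label{tvir}
T^\vir\,=\,R\pi_*\big(F-y^{-1}F^\vee-(1-y^{-1})FF^\vee\big).
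\end{equation}
Let $N^\vir$ be the moving part of (\ref{tvir}), and let $\chi$ be the rank of $R\pi_*F$. Set
$$
W\,=\,\sum_{n_1,\ldots,n_r}q^\chi\ \varpi_*\Big(\frac{\prod_jc_{n_j+n_{j+1}}(G_j)}{e(N^\vir)}\Big)\Big|_{t=1}.
$$
The next lemma is a family version of the formula of \cite{GT} for the virtual classes of the nested Hilbert schemes of \cite{GSY}. The use of an affine bundle is also taken from \cite{GT}.

\begin{lemma}\label{nested}
$PT_\beta=\sum_{|\bb|=\beta}\,p_*\big(W\cap[H_\bb]^\vir\big)$.
\end{lemma}

\begin{proof}
Push a flat family of $T$-fixed pairs forward to $\X$. It becomes $\bigoplus_{j\geq1}F_j\,y^{j-1}$, where the $\O\to F_j$ are stable pairs on the surfaces, together with maps $F_j\to F_{j+1}$ that respect the sections. Conversely, every such chain defines a fixed pair.

The functor $F_j\mapsto F_j^D={\mathcal E}xt^1(F_j,\O)$ is a duality on flat families of pure one-dimensional sheaves. It turns a section of $F_j$ into an extension $0\to\O\to J_j\to F^D_j\to0$, and stability means that $J_j$ is fiberwise torsion free (cf. Appendix B of \cite{PT}). A fixed pair is therefore a chain of fiberwise injections
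$$
\O=J_{r+1}\to J_r\to\cdots\to J_1
$$
of flat families of torsion free sheaves of rank one. Each $J_j$ is an ideal of points $I_j$ twisted by a line bundle, and the maps between these line bundles define the divisors $D_j$. So the fixed locus is the disjoint union, over $\bb$ and the $n_j$, of the closed subschemes of the source of $\varpi$ on which all the compositions
\begin{equation}\label{comp}
I_{j+1}\to\O\to L_j\to L_j|_{\cZ_j}
\end{equation}
vanish.

We have $F_j=1-J_j^\vee$, and the universal sheaf on $Y$ is $1-y$ times the pull-back of $F$. So (\ref{tvir}) is the relative virtual tangent bundle. Its fixed part is
$$
\sum_jR\pi_*\big(J_{j+1}^\vee J_j-J_j^\vee J_j\big)\,=\,\sum_j\Big(R\pi_*(L_j-1)+R\pi_*(1-I_j^\vee I_j)-G_j\Big).
$$
The first two terms are the relative virtual tangent bundles of $H_{\beta_j}$ and $\X^{[n_j]}$. By Lemma~\ref{zero}, it remains to realize $G_j$, over an affine base, as a vector bundle with a section that vanishes exactly where (\ref{comp}) does.

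Choose a locally free resolution $0\to A_1\to A_0\to I_{j+1}\to0$, and form the vector bundles
$$
Q_i=\pi_*\big(A_i^\vee\otimes L_j|_{\cZ_j}\big),\qquad V=\pi_*\,{\mathcal E}xt^2(\O_{\cZ_{j+1}},L_j).
$$
Then $G_j=Q_0-Q_1+V$. The cokernel of $Q_0\to Q_1$ is $\pi_*\big({\mathcal E}xt^2(\O_{\cZ_{j+1}},L_j)|_{\cZ_j}\big)$, which is a quotient of $V$. Over an affine base, the quotient map lifts to $V\to Q_1$. The kernel of the surjection $Q_0\oplus V\to Q_1$ is a vector bundle of class $G_j$ and rank $n_j+n_{j+1}$. The map (\ref{comp}) is a section of $Q_0$ that maps to zero in $Q_1$, so it is the required section of this kernel.
\end{proof}

\begin{lemma}\label{mult}
There are nonzero $w_{ij},w_j,v_j\in\Q((q))$ and a series $\F(a,K,c)$ with coefficients in $\Q((q))$, of order at least 3 and vanishing at $a=0$, such that for every family
\begin{equation}\label{ptformula}
\widetilde{PT}_\beta=\sum_{|\bb|=\beta}\tilde w(\bb)\,p_*\big(e^{\pi_*\F}\cap[H_\bb]^\vir\big),\qquad
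\tilde w(\bb)=\prod_{i<j}w_{ij}^{\beta_i\beta_j}\prod_jw_j^{\beta_j^2}\,v_j^{d(\beta_j)}.
\end{equation}
\end{lemma}

\begin{proof}
Passing from $PT$ to $\widetilde{PT}$ multiplies the degree $e$ part of $W$ by $\hbar^{e-d(\bb)-K\beta}$, and $K\beta_j=\beta_j^2-2d(\beta_j)$. So it suffices to show that $W$ has the shape $\tilde w\,e^{\pi_*\F}$.

The definition of $W$ makes sense for arbitrary line bundles $L_j$. Write $W=W_0W_1$, where $W_0$ is the term with all $n_j=0$. In that term, $R\pi_*F$ and the weight spaces of $N^\vir$ are sums of terms $\pm R\pi_*(\mbox{line bundle})$, which cancel when all $L_j$ are trivial. By Grothendieck-Riemann-Roch (GRR), $W_0$ has the required shape.

The series $W_1=1+O(q)$ involves the difference between $N^\vir$ and its value at $n_j=0$. The weight spaces of this difference have ranks that depend only on the $n_j$. Apply GRR, and then the induction of Ellingsrud, G\"ottsche and Lehn (Sections 1--3 of \cite{EGL}) to one Hilbert scheme at a time. That induction replaces $\X^{[n]}$ by $\X^{[n-1]}\times_B\X$. It uses only the incidence variety $\P(I)$ and the exact sequence relating the two ideal sheaves on it, and these exist relative to $B$ and equivariantly. It shows that each homogeneous part of each $q$-coefficient of $\log W_1$ is a universal polynomial in the classes $\kappa_\mu=\pi_*\mu$, where $\mu$ runs over the monomials in $c_1(L_j)$, $K$ and $c$.

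The same polynomials compute $\log W_1$ for a disjoint union of copies of $\cx^2$ with a torus action, if push-forwards are defined by localization. There $\log W_1$ and the $\kappa_\mu$ are additive over the copies. On one copy, with tangent weights $\ep_1,\ep_2$, the $\kappa_\mu=\mu/\ep_1\ep_2$ are linearly independent functions of the weights. The Zariski closure of a subsemigroup of a complex vector space is a linear subspace. Hence the sums of the vectors $(\kappa_\mu)$ are dense in any finite set of coordinates. Our polynomials are therefore additive, and so linear. Thus $\log W_1=\pi_*\F_1$ for a series $\F_1$, which is determined by $\cx^2$.

If $L_r$ is trivial, then $G_r=\pi_*\O_{\cZ_r}$ has a nowhere zero section for $n_r>0$, and only $n_r=0$ contributes. So the series $\F_1$ for different $r$ are compatible and vanish at $a=0$. Their terms of degree less than 2 push forward to zero in a family. Their quadratic terms are absorbed into $\tilde w$.
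\end{proof}

\section{Local Models}

Lemma~\ref{pardon} says that the sum (\ref{ptformula}) is regular at $q=-1$. In this section we show that each of its ingredients is regular. The first model is a rational curve thickened in the direction of $\omega_\pi$. The calculation is similar to that of Kool and Thomas \cite{KT} for a canonical curve.

\begin{lemma}\label{curve}
The series $w_n$ and $v_n$ are units of $\Lambda$ with positive values at $q=-1$. These values are the ones prescribed by the second product in (\ref{weight}).
\end{lemma}

\begin{proof}
Let $C$ be a smooth rational curve in a surface, with $C^2=k$ and $KC=\kappa=-2-k$. Take $D_n=C$ and $D_j=0$ for $j\ne n$. We compute the degree zero part $W^0$ of $W$.

The maps (\ref{comp}) vanish on the space $M$ of chains $\cZ_1\subset\cdots\subset\cZ_n\subset C$. This is $\P^{b_0}\times\cdots\times\P^{b_{n-1}}$, where the $b_i$ are the successive differences of the lengths. Let $x_i$ be the hyperplane classes. Write $[z]$ for the equivariant line bundle on $M$ whose first Chern class at $t=1$ is $z$, and put $\{z\}=[1-z]-[z]$. We have $F=\sum_{i=0}^{n-1}y^i\,\O_C(\cZ_{i+1})$, and the $i$-th summand is $\O_C(d_i)\boxtimes[z_i]$ with
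$$
d_i=b_0+\cdots+b_i-i\kappa,\qquad z_i=x_0+\cdots+x_i-i .
$$
Let $F^*$ be the dual of $F$ on $C$. By adjunction and Serre duality, (\ref{tvir}) equals $V-\mathfrak t\,V^\vee$ with $V=R\Gamma(C,F-FF^*+y^{-1}FF^*)$. Since $\{1-z\}=-\{z\}$, this gives
$$
-T^\vir\,=\,\sum_i(d_i+1)\{z_i\}+k\sum_{i,j}\{z_i-z_j\}.
$$
The class $\prod c_{n_j+n_{j+1}}(G_j)$ is the push-forward of the Euler class of the excess bundle on $M$. That bundle has class
$$
T_M-(T^\vir)^{fix}+R\Gamma\O_C(C)\,=\,\sum_{i\geq1}\big((b_i+k+1)[x_i]-(k+1)[0]\big),
$$
so its Euler class is $\prod_{i\geq1}\binom{b_i+k+1}{b_i}x_i^{b_i}$. We may therefore set $x_i=0$ for $i\geq 1$ in the moving part. The double sum then contributes $((-1)^{n-1}n)^k$. Put $Q=-q$, $x=x_0$ and $g_i=Q^{n-i}(n-x)/(i-x)$. Since $\chi=\sum(d_i+1)$,
$$
W^0=\big((-1)^{n-1}n\big)^k\sum_{b_0,\ldots,b_{n-1}}\ \underset{x=0}{\rm Res}\ \ g_0^{\,b_0+1}\prod_{i=1}^{n-1}\binom{b_i+k+1}{b_i}g_i^{\,b_i-\kappa}\,dx.
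$$
For $i\geq1$, the sum over $b_i$ is $(g_i^{-1}-1)^\kappa$. The sum over $b_0$ is given by Lagrange's formula at the root $x=-nQ^n/(1-Q^n)$ of $g_0=1$. Hence
$$
W^0=\big((-1)^{n-1}n\big)^k\,\frac{-nQ^n}{(1-Q^n)^2}\ \prod_{i=1}^{n-1}\Big(\frac{iQ^{i-n}+(n-i)Q^i-n}{n}\Big)^\kappa .
$$
Near $Q=1$, the middle factor is asymptotic to $1/(n\hbar)$, and the $i$-th bracket to $-i(n-i)\hbar/2$. Also $K\beta+d(\bb)=(n-1)\kappa-1$. So $\tilde w=w_n^kv_n^{k+1}=\hbar^{1-(n-1)\kappa}\,W^0$ is a unit of $\Lambda$, with value $n^{k-1}\big((n-1)!^2/2^{n-1}\big)^\kappa$. Taking $k=0$ and $k=-1$ proves the lemma.
\end{proof}

The second model depends on integers $l,N\geq 1$ and a vector $\mm=(m_1,\ldots,m_r)$ of nonnegative integers. Let $\cx^*$ act on the Hirzebruch surface $\P(\O\oplus\O(l))$ with weights $(1,l)$ at the origin $o$ of the standard chart $(x,y)$, where $x$ is the coordinate on the base. The sections $y=\lambda x^l$ are invariant, and the fiber $x=\infty$ is fixed pointwise. Choose $\sum m_j$ of these sections. On each one, blow up the point at infinity $N$ times, always on the proper transform. Call the resulting surface $X(l,\mm,N)$.

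The proper transforms $C_\alpha$ satisfy $C_\alpha^2=l-N$ and $C_\alpha C_{\alpha'}=l$ for $\alpha\ne\alpha'$. Each contains one fixed point besides $o$, with tangent weight $-1$ and normal weight $N$. Divide the $C_\alpha$ into groups of sizes $m_j$, and let $\beta_j$ be the sum of the $j$-th group. We call $\bb$ the {\em principal sequence}, and put $\beta=|\bb|$. The Borel construction gives families over all $\P^n$, and we record their invariants in $H^*(\P^\infty)=\Q[[\ep]]$.

\begin{lemma}\label{dominate}
Fix $l$ and $\mm$. There is an $N_0$ such that the following holds for $N>N_0$. Every nonempty $H_{\bb'}$ with $|\bb'|=\beta$ is a reduced point. The equivariant class $[H_\bb]^\vir$ is a nonzero multiple of $\ep^{-d(\bb)}$, and $[H_{\bb'}]^\vir$ is divisible by $\ep^{-d(\bb)+N-N_0}$ for $\bb'\neq\bb$.
\end{lemma}

\begin{proof}
For large $N$ the intersection matrix of the $C_\alpha$ is negative definite. An effective combination of them is then the only effective divisor in its class. The surface is rational, so this proves the first assertion. It also shows that $\beta_j'=\sum_\alpha\mu_{j\alpha}C_\alpha$ with $\mu_{j\alpha}\geq 0$, where $\sum_jj\mu_{j\alpha}$ is the index of the group containing $C_\alpha$. By adjunction,
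$$
-d(\bb')\,=\,N\sum_{j,\alpha}\tfrac12\,\mu_{j\alpha}(\mu_{j\alpha}+1)+O(1).
$$
The coefficient of $N$ is $\sum m_j$ for the principal sequence, and is larger for all others.

It remains to show that the obstruction space $H^1(\O(D_j))$ of the principal sequence has no zero weight. Before the blow-ups, $\O(D_j)$ has no higher cohomology and has $m_j+1$ independent invariant sections. Each blow-up on $D_j$ subtracts from $R\Gamma\O(D_j)$ the normal line of $D_j$ at the center. On each of the $m_j$ curves, these lines have weights $0,1,\ldots,N-1$. So the invariant part of $R\Gamma\O(D_j)$ has rank 1. This is accounted for by $H^0$, and $H^2=0$.
\end{proof}

Below we regard a polynomial in $K$ and $c$ as a symmetric polynomial in the tangent weights $\ep_1,\ep_2$.

\begin{lemma}\label{detect}
Let $J$ be a finite set of indices. Let $\varphi$ be a homogeneous polynomial of degree $e+2\geq2$ in $K$, $c$ and the $a_j$ with $j\in J$, with coefficients in a $\Q$-vector space, that vanishes at $a=0$. Suppose that $\pi_*\varphi=0$ on the principal sequence for every $l$, every $\mm$ supported in $J$, and all sufficiently large $N$. Then $\varphi=0$.
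\end{lemma}

\begin{proof}
Only the fixed points on the $C_\alpha$ contribute to the localization formula. If $\mathbf e_j$ are the unit vectors, then
$$
\ep^{-e}\,\pi_*\varphi\,=\,\frac1l\,\varphi(l\mm;1,l)-\frac1N\sum_jm_j\,\varphi(N\mathbf e_j;-1,N).
$$
This is a polynomial in $l,\mm,N$, so it vanishes identically. The second term is linear in $\mm$, and hence $\varphi=\sum a_j\varphi_j(\ep_1,\ep_2)$. Then $\varphi_j(1,l)=\varphi_j(-1,N)$ for all $l$ and $N$, so $\varphi_j$ is a multiple of $\ep_1^{e+1}$. It is symmetric, and therefore zero.
\end{proof}

\begin{prop}\label{limit}
The series $w_{ij}$ are units of $\Lambda$, and $\F$ has coefficients in $\Lambda$.
\end{prop}

\begin{proof}
By Lemmas~\ref{pardon}, \ref{mult} and \ref{dominate}, for the principal sequence of $X(l,\mm,N)$ we have
\begin{equation}\label{test}
\tilde w(\bb)\,e^{\pi_*\F}\ \in\ \Lambda[[\ep]]\qquad \mbox{modulo}\ \ \ep^{N-N_0}.
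\end{equation}
Suppose $\tilde w(\bb)$ is a unit for all $\mm$ supported in $J$. Take logarithms in (\ref{test}), and apply Lemma~\ref{detect} with coefficients in $\Q((q))/\Lambda$. We find that $\F$ has coefficients in $\Lambda$ once the $a_j$ with $j\notin J$ are set to zero. By Lemma~\ref{curve}, this applies when $J$ has one element. It applies to every $J$ as soon as the $w_{ij}$ are units, so only this remains to be shown.

Taking $l=1$ and $\mm=\mathbf e_i+\mathbf e_j$ in (\ref{test}) gives $w_{ij}\in\Lambda$. For the inverse, take $l=1$ and $\mm=\mathbf e_n$. There is a single curve $C$, with $C^2=-\nu\leq-2$ say, and $\beta=nC$. We have $-d(C)=\nu-1$, and $-d(\mu C)\geq3\nu-2$ for $\mu\geq2$. So the coefficient of $\ep^{2\nu-2}$ in (\ref{ptformula}) comes only from the principal sequence and from the sequences with $\beta_i=\beta_j=C$, where $i<j$ and $i+j=n$. By the case $J=\{n\}$, the principal sequence contributes an element of $\Lambda$. The other sequences all have the same nonzero virtual class. Therefore
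$$
\sum_{i<j,\ i+j=n}v_iv_j\,y_{ij}^{\,\nu}\ \in\ \Lambda\quad\mbox{for all }\nu\geq2,\qquad y_{ij}=(w_iv_iw_jv_jw_{ij})^{-1}\in\Q(q).
$$
Collect the terms with equal $y_{ij}$. The resulting coefficients are nonzero, because the $v_i$ are positive at $q=-1$. Inverting a Vandermonde matrix shows that the pole order of $y_{ij}^\nu$ at $q=-1$ is bounded independently of $\nu$. Hence $y_{ij}\in\Lambda$, and so $w_{ij}^{-1}\in\Lambda$.
\end{proof}

Define $\Phi_\emptyset=\F|_{q=-1}$. Until Lemma~\ref{constants}, the weight $w(\bb)$ in (\ref{bracket}) will mean the nonzero number $\tilde w(\bb)|_{q=-1}$. Setting $q=-1$ in (\ref{ptformula}) gives, for every family,
\begin{equation}\label{base}
Z_\beta\,=\,\la1\ra_\beta .
\end{equation}

\section{Descendants and Blow-ups}

Let $\X\to B$ be a family with a section $s$, whose normal bundle is $\cN$. Let $\rho:\X'\to\X$ be the blow-up of $s$, with exceptional divisor $E=\P(\cN)$. Define $Z^\circ_{\beta,m}(\tau)$ as the invariant of $\X'$ in class $\beta-mE$, with the insertions pulled back by $\rho$, where we use only the maps that have no connected component contracted by $\rho$.

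Give $\tau_k(\gamma)$ the {\em weight} $k+1$. Put $\theta_m=\tau_{m-1}([s])$, and $\theta_\lambda=\prod\theta_{\lambda_a}$ for a partition $\lambda$. The following is an absolute/relative correspondence in the manner of \cite{MP1} and \cite{HLR}.

\begin{prop}\label{blowup}
Given $m\geq 1$ and $k_1,\ldots,k_n$, there are polynomials $C_{I,\lambda}\in\Q[K,c]$, independent of all other data, such that
$$
Z^\circ_{\beta,m}(\tau)\,=\,\sum_{I,\lambda}s^*\big(C_{I,\lambda}\,\gamma_{I^c}\big)\,Z_\beta(\tau_I\,\theta_\lambda).
$$
In each term, the weight of $\tau_I\theta_\lambda$ is at most that of $\tau\theta_m$. The terms of equal weight add up to $Z_\beta(\tau\,b_m)$, where
\begin{equation}\label{bm}
1+\sum_{m\geq1}b_mz^m\,=\,\exp\sum_{m\geq1}\alpha_m\theta_mz^m
\end{equation}
for certain universal rational numbers $\alpha_m$.
\end{prop}

\begin{proof}
Deformation to the normal cone degenerates $\X$ to $\X'\cup_E\P(\cN\oplus\O)$, and $s$ to the zero section. Blowing up this moving section gives a degeneration of $\X'$. Apply the degeneration formula \cite{Li}, relative to $B$, to both. In each case we call the second component the bubble.

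The relative diagonal of $E\to B$ splits in the basis $1,\xi$, where $\xi=c_1(\O_{\P(\cN)}(1))$. On the side of $\X'$, record a contact of order $\mu$ with insertion 1 as a part $2\mu-1$ of a partition $\nu$, and one with insertion $\xi$ as a part $2\mu$. The dual insertions on the bubble have degrees 1 and 0.

A connected curve in $(\X',E)$ with a contact point has positive intersection with $E$, so $\rho$ does not contract it. Our condition on components therefore says the following: $\rho$ contracts no connected component on the side of $\X'$, and every connected component in the bubble has a contact point. Write $Rel(\tau_J|\nu)$ for the resulting relative invariants of $(\X',E)$, in the class over $\beta$ determined by $\nu$.

On the bubble, $\gamma_i$ restricts to $s^*\gamma_i$ and factors out. What remains is a $GL_2$-equivariant invariant of $\P^2$, or of its blow-up at the origin, relative to the line at infinity. It is a universal polynomial in $s^*K$ and $s^*c$. Consider one connected component in the bubble. Suppose it has genus $g$, contacts $\nu$, insertions $\theta_\lambda$ and $\tau_{k_i}(1)$ for $i\in I'$, and intersection $m'$ with the new exceptional curve ($m'=0$ in $\P^2$). By a dimension count, its invariant has degree
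\begin{equation}\label{count}
|\lambda|+m'+\sum_{i\in I'}(k_i-1)-|\nu|-\big(g+\ell(\nu)-1\big),
\end{equation}
and it vanishes if this number is negative.

Thus both $s^*\gamma_{I^c}\,Z_\beta(\tau_I\theta_\lambda)$ and $Z^\circ_{\beta,m}(\tau)$ are universal $\Q[K,c]$-linear combinations of the classes $s^*\gamma_{J^c}\,Rel(\tau_J|\nu)$. Give these three classes the weights of $\tau_I\theta_\lambda$, $\tau\theta_m$ and $\tau_J\theta_\nu$. By (\ref{count}), the weight never increases. It is preserved only if no $\tau_{k_i}(\gamma_i)$ goes to the bubble and every component there has genus zero, has one contact, and contributes a rational number.

Encode $\nu$ by the monomial $\prod y_{\nu_a}$. Disconnected invariants are exponentials of connected ones. So the weight preserving parts of the two expansions are
$$
\exp\sum_it_i\theta_i\ \longmapsto\ \exp\sum_if_i(t)\,y_i
\qquad\mbox{and}\qquad [z^m]\,\exp\sum_if_i'\,z^iy_i .
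$$
Here $f_i'\in\Q$, and $f_i$ is a polynomial of weight $i$ when $t_j$ has weight $j$. Write $i=2\mu-\delta$ with $\delta\in\{0,1\}$. The coefficient of $t_i$ in $f_i$ is $\mu$ times the genus zero invariant $\la\tau_{i-1}(pt)\,|\,(\mu,\xi^\delta)\ra$ of $\P^2$ relative to a line, in degree $\mu$. This invariant is nonzero by Section 7 of \cite{HLR}.

The first expansion is therefore triangular, with respect to the weight and then the number of parts, and has nonzero rational diagonal entries. Invert it and substitute into the second. The equations $f_i(t)=f_i'z^i$ have a unique solution, which has the form $t_i=\alpha_iz^i$. This gives (\ref{bm}).
\end{proof}

\begin{lemma}\label{nonzero}
$\alpha_m\neq0$ for all $m\geq1$.
\end{lemma}

\begin{proof}
Fix a line $L\subset\P^2$ and a point $p_\infty\in L$. Consider connected genus zero relative maps of degree $m$ with a single contact, of order $m$, at $p_\infty$. Inserting descendants of a point defines a linear functional $\phi$ on the polynomials of weight $2m-1$ in the $\theta_i$.

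For a partition $\lambda$ of $m$, blow up general points $p_0,p_1,\ldots,p_{\ell(\lambda)}$. Let $N_\lambda$ be the invariant with the same contact condition in the class $mL-(m-1)E_0-\sum\lambda_aE_a$. Run the preceding proof at all these points at once. Outside the bubbles, every connected component meets $L$, so there is only one. The total genus is zero, so each component in a bubble has genus zero and one contact. Only the weight preserving terms survive, and with $b_0=1$ we get
$$
N_\lambda\,=\,\phi\Big(b_{m-1}\prod_ab_{\lambda_a}\Big).
$$

We claim that $N_\lambda=1$ for $\lambda=(1^m)$, and that $N_\lambda=0$ otherwise. Project from $p_0$. A relative map in our class has exactly one horizontal component, and its image $\Gamma$ is a section. Let $r_a$ be the multiplicity in the image cycle of the proper transform of the line $p_0p_a$. Intersecting the cycle with $E_a$ gives $\lambda_a\leq\Gamma E_a+r_a$.

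If $\Gamma=L$, then $\Gamma E_a=0$ and $\sum r_a\leq m-1$, which is impossible. So the part of the curve in the expansion along $L$ lies in fibers, and the image meets $L$ only at $p_\infty$. Hence all $r_a=0$. It follows that $\lambda=(1^m)$ and that $\Gamma$ passes through $p_1,\ldots,p_m$. In suitable affine coordinates centered at $p_0$, the curve $\Gamma$ has an equation $x^{e}+f(x,y)=0$, with $e\leq m$ and $f$ homogeneous of degree $e-1$. Passing through $m$ general points forces $e=m$ and determines a unique such curve, which is irreducible. Its proper transform is a smooth rational curve whose normal bundle, twisted by $-mp_\infty$, has degree $-1$. So it counts once, and the claim follows.

By (\ref{bm}), $\alpha_m\theta_m$ is the coefficient of $z^m$ in $\log\big(1+\sum b_iz^i\big)$. The claim now gives $\alpha_m\,\phi(b_{m-1}\theta_m)=(-1)^{m-1}/m$.
\end{proof}

\section{Calculation}

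For a set partition $P$ of $\{1,\ldots,n\}$, let $R_P$ be the completed tensor product of copies of $R$ indexed by the blocks. For $\Psi=\bigotimes\Psi_I$, put $\Psi[\gamma]=\prod_{I\in P}\pi_*(\gamma_I\Psi_I)$, and extend this to $R_P$ by linearity and continuity. A {\em universal expression} in $\gamma_1,\ldots,\gamma_n$ is a sum $\sum_P\Psi_P[\gamma]$ with $\Psi_P\in R_P$.

\begin{lemma}\label{step1}
For all $k_1,\ldots,k_n$ there is a universal expression $U$ such that $Z_\beta(\tau)=\la U\ra_\beta$ for every family and all $\beta$ and $\gamma_i$.
\end{lemma}

\begin{proof}
We use induction on the weight and, for fixed weight, descending induction on the number of insertions. The case of weight zero is (\ref{base}).

Consider $\tau\,\tau_{m-1}(\gamma)$. Pull the family back to each component of $\X$, and let $s$ be the diagonal section. Then $Z_\beta(\tau\,\tau_{m-1}(\gamma))=\pi_*\big(\gamma\,Z_\beta(\tau\theta_m)\big)$. Call an expression {\em pointed} if it is universal in $\gamma_1,\ldots,\gamma_n,[s]$. Each of its terms has one factor $\pi_*([s]\gamma_I\Psi)=s^*(\gamma_I\Psi)$. Multiplying by $\gamma$ and pushing forward turns this factor into $\pi_*(\gamma\gamma_I\Psi)$. So it suffices to show that $Z_\beta(\tau\theta_m)$ is given by a pointed expression, for families with a section.

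By Proposition~\ref{blowup} and Lemma~\ref{nonzero}, we can solve for $Z_\beta(\tau\theta_m)$. The answer involves $Z^\circ_{\beta,m}(\tau)$, and terms $Z_\beta(\tau_I\theta_\lambda)$ that have smaller weight, or equal weight and more insertions. The induction hypothesis applies to the latter. They give pointed expressions, since $[s]^2=c\,[s]$ and a product of factors $s^*(\cdot)$ is again such a factor. It remains to treat $Z^\circ_{\beta,m}(\tau)$.

A stable map to $\X'$ splits into the connected components contracted by $\rho$ and the others. The former map to $E=\P(\cN)$. Their invariants with insertions $\tau_I$ are $s^*\gamma_I$ times universal series in $s^*K$ and $s^*c$. The empty curve contributes 1, so this factorization can be inverted:
\begin{equation}\label{invert}
Z^\circ_{\beta,m}(\tau)\,=\,\sum_{e\geq0}\,\sum_I\,s^*(\zeta_{e,I}\,\gamma_{I^c})\,Z^{\X'}_{\beta-(m+e)E}(\tau_I)
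\end{equation}
with universal $\zeta_{e,I}\in\Q[[K,c]]$. The induction hypothesis applies to the invariants of $\X'$ on the right. It expresses them as sums over sequences $\beta_j'=\beta_j-m_jE$ with $m_j\in\Z$. We compare the term of $\bb'$ with the term of $\bb$ for $\X$.

\begin{itemize}
\item Since $E$ is orthogonal to the $\beta_j$, the ratio $w(\bb')/w(\bb)$ depends only on the $m_j$.

\item The scheme $H_{\beta_j'}$ is the locus in $H_{\beta_j}$ of divisors that vanish to order at least $m_j$ along $s$. It is all of $H_{\beta_j}$ if $m_j\leq 0$. Its universal divisor is $\rho^*D_j-m_jE$. The virtual tangent bundles differ by the class of $s^*\O(D_j)\otimes V$, where $V=\pi_*(\O/I_s^{m_j})$ for $m_j\geq0$ and $V=\pi_*R^1\rho_*\O(-m_jE)$ for $m_j<0$. Apply Lemma~\ref{zero}, with the jet of the equation of $D_j$ or the zero section. The virtual class is multiplied by $s^*$ of a universal homogeneous polynomial in $a_j,K,c$. This polynomial has degree $m_j(m_j+1)/2$, and it is divisible by $a_j$ if $m_j>0$.

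\item The classes $D_j$, $K$ and $c$ of $\X'$ differ from their pull-backs by universal classes supported on $E$. So, for $\Psi\in R$, the push-forward of $\gamma_I\Psi$ from $\X'$ equals $\pi_*(\gamma_I\Psi)+s^*(\gamma_I\Psi')$. Here $\Psi\mapsto\Psi'$ is a continuous linear map of degree $-2$ that depends only on the $m_j$. In particular, $e^{\pi_*\Phi_\emptyset}$ is multiplied by $s^*e^{\Phi_\emptyset'}$.
\end{itemize}

So each choice of $(m_j)$ contributes a pointed expression to (\ref{invert}). We must check that the sum over all $(m_j)$ with $\sum jm_j\geq m$ converges. Set $a_j=0$ for $j>r$, and discard the terms of degree greater than $N$. A surviving $(m_j)$ has $m_j\leq0$ for $j>r$ and $\sum m_j(m_j+1)/2\leq N$. Hence $\sum_{m_j>0}jm_j\leq rN$. Together with $\sum jm_j\geq m$, this leaves finitely many choices.
\end{proof}

For $n\geq1$, let $\Phi_{k_1\cdots k_n}\in R$ be the term $\Psi_P$ of $U$ for which $P$ has a single block.

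\begin{lemma}\label{step2}
We have $\Psi_P=\bigotimes_{I\in P}\Phi_{k_I}$ for every $P$. The series $\Phi_{k_1\cdots k_n}$ are determined by the invariants of the surfaces $X(l,\mm,N)$, are symmetric in the $k_i$, and vanish at $a=0$.
\end{lemma}

\begin{proof}
Fix a partition $P_0$. Take a disjoint union of surfaces $X(l,\mm,N)$, one for each block, each with its own $l$, $\mm$ and equivariant parameter $\ep$. Let $\gamma_i$ be the class of the point $o$ in the surface whose block contains $i$. By Lemmas~\ref{dominate} and \ref{step1},
\begin{equation}\label{ratio}
Z_\beta(\tau)/Z_\beta\,=\,\sum_{P\ {\rm refines}\ P_0}\Psi_P[\gamma]\qquad\mbox{modulo degree }N-N_0,
\end{equation}
where the right side is evaluated on the principal sequence. Each of its factors has the form
$$
\pi_*(\gamma_I\Psi)\,=\,(l\ep^2)^{|I|-1}\,\Psi(l\mm\ep;\ep,l\ep).
$$
This does not depend on $N$, so letting $N$ grow determines the right side of (\ref{ratio}) in all degrees. The points $(l\mm\ep;\ep,l\ep)$ are Zariski dense. Hence (\ref{ratio}) determines $\Psi_{P_0}$ from the $\Psi_P$ with more blocks.

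The left side of (\ref{ratio}) is a product over the blocks of $P_0$. The factorization follows by induction on $n$ and descending induction on the number of blocks. When $P_0$ has one block, we see that $\Phi_{k_1\cdots k_n}$ is uniquely determined, and hence symmetric. Finally, take $\mm=0$. Then $\beta=0$ and $Z_0(\tau)=0$, which gives the vanishing at $a=0$ by induction on $n$.
\end{proof}

\begin{lemma}\label{constants}
We have $w_{ij}(-1)=\big(\frac{j+i}{j-i}\big)^2$. The linear part of $\Phi_k$ is $\sum_j\varphi_{k,j}\,a_j$, where
$$
\varphi_{k,j}=\frac{k!\;j^{2k+1}}{(-2)^k\,(2k+1)!}.
$$
Moreover, $\Phi_0=\sum_jja_j$.
\end{lemma}

\begin{proof}
Let $E$ be an exceptional curve in a surface, and let $\gamma$ be a divisor class with $\gamma E=1$. Written in the character basis, and without contracted components, the spin GW/Hurwitz correspondence for $\P^1$ \cite{GKLS} reads
$$
Z_{eE}\Big(\exp\sum_kx_k\tau_k(\gamma)\Big)=\sum_\lambda\ \prod_{j\in\lambda}\frac{2^{j-1}}{j!^2}\prod_{\substack{i,j\in\lambda\\ i<j}}\Big(\frac{j-i}{j+i}\Big)^2\exp\sum_k\sum_{j\in\lambda}\varphi_{k,j}\,x_k ,
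$$
where $\lambda$ runs over the partitions of $e$ into distinct parts.

Since $d(\mu E)<0$ for $\mu\geq2$, formula (\ref{main}) gives a sum over the same partitions, with $\beta_j=E$ for $j\in\lambda$. Its terms are $w(\bb)\exp\sum_k\sum_{j\in\lambda}\varphi'_{k,j}x_k$, where $\varphi'_{k,j}$ is the coefficient of $a_j$ in $\Phi_k$.

The exponents in the first sum are distinct, because the odd power sums determine $\lambda$. Distinct exponentials are linearly independent. Suppose $\varphi'_{k,j}=\varphi_{k,j}$ for all $j<e$. Then the exponent of $\lambda=(e)$ in the first sum can only match that of $(e)$ in the second. By induction $\varphi'=\varphi$, and then the coefficients agree too. The partitions $(i)$, $(j)$ and $(j,i)$ give the value of $w_{ij}$.

The string equation gives $Z_\beta(\tau_0(1))=0$ in every family. By Lemmas~\ref{dominate} and \ref{detect}, $\Phi_0$ has no terms of degree at least 2.
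\end{proof}

\medskip\noindent
{\bf Proof of Theorem~\ref{family} and the Main Theorem :}
By Lemmas~\ref{curve} and \ref{constants}, the value of $\tilde w(\bb)$ at $q=-1$ is (\ref{weight}). So (\ref{main}) follows from (\ref{base}) and Lemmas~\ref{step1} and \ref{step2}. Lemmas~\ref{dominate} and \ref{detect} show that the surfaces $X(l,\mm,N)$ determine $\Phi_\emptyset$, and Lemma~\ref{step2} shows the same for the other series. This proves Theorem~\ref{family}.

Now put $\Phi=\sum_n\frac1{n!}\sum\Phi_{k_1\cdots k_n}x_{k_1}\cdots x_{k_n}$, and let $B$ be a point. The generating series of the disconnected invariants $Z_\beta(\tau)$ is $GW_X$, and the sum over set partitions in (\ref{main}) exponentiates. This is the formula of the Main Theorem.

By polynomial interpolation, each coefficient of $\Phi$ is computed from finitely many equivariant invariants of the surfaces $X(l,\mm,N)$. The first centers of the blow-ups lie on the pointwise fixed fiber $x=\infty$. Move them along this fiber, taking each on its proper transform, until all lie over one torus fixed point. The later centers are isolated fixed points and move with them. This deforms $X(l,\mm,N)$ equivariantly to a toric surface, and leaves the invariants unchanged. \qed

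\bigskip\noindent
{\bf Proof of Corollaries~\ref{smooth} and \ref{pgzero} :}
A compact K\"ahler surface deforms to a projective one, and its invariants in class zero are given by Hodge integrals and Chern classes. For the other classes, expand each $D_j$ in the Main Theorem into K\"unneth components. The integrals over $X$ are then computed in $H^*(X)$, and those over $[H_{\beta_j}]^\vir$ are SW invariants. A diffeomorphism as in Corollary~\ref{smooth} preserves the chamber, and so preserves the SW invariants up to one overall sign. The sign is $+$ because the class $0$ has invariant 1 on both surfaces.

If $p_g=b_1=0$ and $\beta$ is effective, then $H_\beta$ is a projective space with obstruction bundle $H^1(\O(\beta))\otimes\O(1)$, and $H^2(\O(\beta))=0$. So $[H_\beta]^\vir$ is a linear subspace of dimension $d(\beta)$, and the universal divisor has class $\beta+h$. This gives the formula. For (a) and (b), let $d(\beta)\geq0$. By Riemann-Roch, $\beta$ or $K-\beta$ is effective or zero.

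In case (a), $(2\beta-K)^2\geq K^2>0$. The Hodge index theorem gives $K\beta\geq K^2$ or $K\beta\leq0$. If $K\beta\leq0$ and $H_\beta\neq\emptyset$, then $K\beta=0$ and $\beta^2\geq 0$, so $\beta=0$. If $K\beta\geq K^2$, the same argument applies to $K-\beta$, so $\beta$ is effective unless $\beta=K$. The class $K$ is not effective.

In case (b), $KF=0$ and $F$ is nef. So $\beta$ is effective if $\beta F>0$, and is not if $\beta F<0$. If $\beta$ is effective with $\beta F=0$, then $\beta^2\geq K\beta=0$, and Zariski's lemma shows that $\beta$ is a sum of copies of $F$ and the $F_{m_k}$. \qed

\medskip
\begin{rem}
Let $X$ be a minimal elliptic surface with $p_g>0$ over a curve $C$. Its SW series is $SW(t)=(1-t)^{c_\pi}\prod_k(1-t)/(1-t_{m_k})$, where $c_\pi=\chi(\O_X)-2\chi(\O_C)$ and $t_{m_k}^{m_k}=t$ (cf. \cite{L}). All intersection numbers in (\ref{weight}) vanish, so $w=1$. Without insertions, the Main Theorem says that $GW_X=\prod_{j\geq1}SW(t^j)$, where all the variables are raised to the power $j$. The logarithm of this product is
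$$
-c_\pi\sum_{d>0}\frac{\sigma(d)}{d}\,t^d+\sum_k\sum_{d>0}\frac1d\Big(\sigma(d)-m_k\,\sigma\Big(\frac d{m_k}\Big)\Big)t_{m_k}^d ,
$$
where $\sigma$ is the sum of divisors, extended by zero to non-integers. This agrees with the local invariants found in \cite{LP} and \cite{L}.
\end{rem}

\begin{rem}
Suppose $p_g=b_1=0$. By Lemma~\ref{constants}, a point insertion $\tau_0(pt)$ multiplies the integrand in Corollary~\ref{pgzero} by $\sum jh_j$. With $d(\beta)-\delta$ points, the sequence $(\beta,0,\ldots)$ contributes a polynomial in $\beta^2$, $K\beta$, $K^2$ and $c_2$ that depends only on $\delta$. For plane curves of large degree $e$ no other sequence contributes, so on $\P^2$ this is the node polynomial $N_\delta(e)$ (cf. \cite{V}, \cite{G}).

This gives a check on (\ref{weight}). The invariants of conics through two points and of cubics through four points vanish, whereas $N_3(2)=-32$ and $N_5(3)=-1728$. Let $L$ be the class of a line. In the first case, the sequence $(0,L)$ adds $8\cdot[h_2^2](2h_2)^2=32$. In the second, $(L,L)$ adds $72\cdot[h_1^2h_2^2](h_1+2h_2)^4=1728$.

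A fake projective plane has an ample class $L$ with $L^2=1$ and $K\equiv3L$. By Corollary~\ref{pgzero}(a), the nonzero classes in $\Sigma$ have degree at least 3. So, for a class of degree $e=4$ or $5$, the connected invariants with point insertions are the numbers $N_\delta(-e)$. For instance, every class numerically equivalent to $4L$ has genus 14 invariant $75$ through one point, and genus 13 invariant $2205$.
\end{rem}

\end{document}
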